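\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks,linkcolor=magenta,citecolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\intO}{\int_{\Omega}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\rev}{\leftrightharpoons}

\title[Nonexistence of global weak solutions]{Nonexistence of global weak solutions to mass action reaction-diffusion systems with detailed balance}
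\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider reaction-diffusion systems of reversible chemistry with mass action kinetics, conservation of mass and detailed balance. They have global classical solutions if the reactions are of low order, and global renormalized solutions for every order. It has been an open problem whether they always have global weak solutions, that is, solutions with integrable reaction terms. We prove that they do not, already in dimension one. For any two distinct diffusion coefficients, however close, we construct a network and positive analytic initial data for which the total amount of one species has infinite variation in finite time, and no weak solution reaches that time. The main idea is that unequal diffusion allows a deviation from chemical equilibrium to grow in $L^1$ while its entropy decays. The space and time dependent reaction rates which this requires are then generated exactly by finitely many catalysts, with the help of the Positivstellensatz. We also prove weak-strong uniqueness for weak solutions which are not assumed to satisfy an entropy estimate.
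\end{abstract}

\maketitle
\noindent{\small\textbf{Classification AMS 2020:} 35A01, 35A02, 35D30, 35K57, 35Q92, 14P10.}

\tableofcontents

\section{Introduction and main results}

Let $\Omega=(0,L)$ with $L>0$. This paper concerns concentrations $u=(u_1,\ldots,u_m)$ which evolve according to
\begin{equation}\label{sys}
\begin{cases}
\pa_tu_i-d_i\pa_{xx}u_i=f_i(u), &x\in\Omega,\ t>0,\\
\pa_xu_i(0,t)=\pa_xu_i(L,t)=0, &t>0,\\
u_i(x,0)=u_{i,0}(x), &x\in\Omega,
\end{cases}
\end{equation}
with constants $d_i>0$ and bounded, non-negative initial data. The species $X_1,\ldots,X_m$ take part in finitely many reversible reactions, each of which preserves the number of molecules:
\begin{equation}\label{network}
\sum_i\alpha_i^rX_i\rev\sum_i\beta_i^rX_i,\qquad \alpha^r,\beta^r\in\Z_+^m,\qquad \sum_i\alpha_i^r=\sum_i\beta_i^r .
\end{equation}
The law of mass action with detailed balance gives
\begin{equation}\label{MA}
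f_i(u)=\sum_rk_r(\beta_i^r-\alpha_i^r)R_r(u),\qquad
R_r(u)=\prod_j(e^{\mu_j}u_j)^{\alpha_j^r}-\prod_j(e^{\mu_j}u_j)^{\beta_j^r},
\end{equation}
where $k_r>0$ and $\mu_j\in\R$ are constants. These nonlinearities have the following properties.
\begin{enumerate}[label=(A\theenumi),ref=A\theenumi]
\item\label{A1} (Local Lipschitz continuity and quasi-positivity) Each $f_i$ is locally Lipschitz on $\R_+^m$, and $f_i(u)\ge0$ whenever $u_i=0$.
\item\label{A2} (Mass conservation) $\sum_if_i(u)=0$ for $u\in\R_+^m$.
\end{enumerate}
\begin{enumerate}[label=(E),ref=E]
\item\label{E} (Entropy inequality) $\sum_if_i(u)(\log u_i+\mu_i)\le0$ for $u\in(0,\infty)^m$.
\end{enumerate}

Global classical solutions are known to exist under restrictions on the growth of the $f_i$. Quadratic growth is admissible in all dimensions \cite{Kanel,CGV,Souplet,FMT}, and a quadratic intermediate sum condition suffices up to dimension four \cite{BDD}. In dimension one, cubic growth was treated in \cite{GV}. Sun, Tang and Yang \cite{STY} reached slightly super-cubic growth under mass control, and a cubic intermediate sum condition under \eqref{E}; in \cite{YKSTZ} the latter result was obtained under mass control alone. Higher growth is allowed if the diffusion coefficients are close to each other, in a way which depends on the growth rate \cite{CDF}. On the other hand, Pierre and Schmitt \cite{PS1,PS2} constructed mass dissipating systems, with nonlinearities depending on $(x,t)$, whose solutions become unbounded in finite time.

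The solutions in \cite{PS1,PS2} continue as \emph{weak solutions}: the reaction terms belong to $L^1(\Omega\times(0,T))$ and the equations hold in the sense of distributions. This made weak solutions the natural candidates for a general existence theory, see the survey \cite{Pierre10}. They exist globally whenever the reaction terms are a priori bounded in $L^1$ \cite{Pierre03}, in particular for quadratic systems \cite{DFPV}. For reactions of arbitrary order, Fischer \cite{Fischer15} avoided the missing $L^1$-bound by constructing global \emph{renormalized solutions} under \eqref{A1} and \eqref{E}. These are weak solutions if their reaction terms are integrable. To our knowledge it has remained open whether every system \eqref{sys}--\eqref{MA} has global weak solutions, in any dimension, and hence whether renormalization is really needed for reversible chemistry.

\medskip
Our main result answers this question.

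\begin{theorem}[No global weak solution]\label{th1}
Let $\Omega=(0,L)$, $0<d<d'$, $\gamma>0$ and $N_*>0$. There exist a network \eqref{network} with mass action kinetics \eqref{MA}, diffusion coefficients $d_i\in\{d,d'\}$, positive real analytic initial data and a time $T<\infty$ with the following properties. The system \eqref{sys} has a positive classical solution on $[0,T)$, which satisfies
\begin{equation}\label{upper}
u_i(x,t)\le C\big(|x-L/2|^2+T-t\big)^{-\gamma}\qquad\text{for all } i=1,\ldots,m,
\end{equation}
and, for all $t$ close to $T$,
\begin{equation}\label{lower}
\int_0^t\Big|\intO f_1(u(x,t'))\,dx\Big|\,dt'\ge(T-t)^{-N_*}.
\end{equation}
Moreover, \eqref{sys} has no weak solution on $(0,T)$.
\end{theorem}

\begin{remark}\hfill
\begin{itemize}
\item For these data the global renormalized solutions of \cite{Fischer15} are not weak solutions. By \eqref{lower}, the function $t\mapsto\intO u_1dx$ has infinite variation on $(0,T)$, so that $f_1(u)$ does not even extend to a finite measure.
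\item If $d=d'$, then $\sum_iu_i$ solves the heat equation and all classical solutions are global. The assumption on the diffusion coefficients is therefore optimal.
\item Given $p<\infty$, we may choose $\gamma$ so small that $u\in L^\infty(0,T;L^p(\Omega))$. Thus no a priori estimate in a fixed $L^p$-space implies weak solvability for all networks.
\item The theorem holds on rectangular boxes in every dimension: take data depending on one variable and use Theorem \ref{th3} below.
\item We do not estimate the number of species or the order of the reactions, and we do not claim that the example is stable under perturbation of the data.
\end{itemize}
\end{remark}

We first prove a version of Theorem \ref{th1} in which the rate coefficients vary in space and time. They belong to a class of \emph{elementary} functions, which are algebraic in $t$, $\cos x$, and the sine and cosine of one rapidly varying phase (Definition \ref{def-el}). From now on a species and its concentration are denoted by the same letter, and $k_rR_r(u)$ is called the \emph{net rate} of the reaction $r$.

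\begin{theorem}[Variable rate coefficients]\label{th2}
Let $L=\pi$, $T=\frac12$, $0<d<d'$ with $d+d'=2$, and $N_*>0$. Let $\gamma>0$ be rational and small. There is a network \eqref{network} with eight species, diffusion coefficients in $\{d,d'\}$ and positive elementary rate coefficients $k_r$, which has a positive elementary solution satisfying \eqref{upper} and \eqref{lower}. It contains a reaction $F\rev Y$ with $\mu_F=\mu_Y=0$, whose net rate $j_0$ satisfies $\inf j_0>0$, and
\begin{equation}\label{fuel}
Y<1,\qquad F>2,\qquad F>c\,\big(T-t+\tfrac18\cos^2x\big)^{-\gamma}.
\end{equation}
\end{theorem}

We now explain the ideas behind Theorem \ref{th2}. The entropy dissipated by a reaction is its net rate times the logarithm of the quotient of the two monomials in $R_r$. Hence the net rate is integrable on any set where this quotient stays away from one. So it is not enough to make the solution blow up: an infinite amount of matter has to react \emph{arbitrarily close to chemical equilibrium}. A small deviation $z=(z_1,z_2)$ from equilibrium obeys, to first order,
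\begin{equation}\label{lin}
\pa_tz_i-d_i\pa_{xx}z_i=-\sum_\nu k_\nu(x,t)\,(\nu\cdot z)\,\nu_i,\qquad k_\nu\ge0,
\end{equation}
with finitely many $\nu\in\Z^2$. The $L^2$-norm of $z$ always decreases, and so does the $L^1$-norm of $|z|$ if $d_1=d_2$. We show that if $d_1\ne d_2$, then for suitable $k_\nu$ there are pulses of width $\sqrt t$ and height $t^{-\kappa}$ with $\kappa<\frac12$. Their mass grows. A very narrow pulse can thus be created with little fuel, and removed by the reactions after it has gained much more mass than it cost. We repeat this infinitely often before time $T$.

To pass to Theorem \ref{th1}, we write the $k_r$ as polynomials with non-negative coefficients in $F$ and in new species, which act as catalysts. The new species are small, so that their oscillations consume little fuel, and high powers of $F$ compensate for their smallness. Turning explicit functions into solutions of a polynomial system by adding unknowns is a classical device for ordinary differential equations, see e.g.\ \cite{Kerner}. The difficulty here is that the catalysts must themselves be governed by reversible reactions with positive rate constants, which call for further catalysts. We use the theorems of Krivine and Stengle to show that finitely many suffice.

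\medskip
It remains to exclude weak solutions which leave the classical solution before time $T$. Fischer \cite{Fischer17} proved weak-strong uniqueness for renormalized solutions, which by definition satisfy $\nabla\sqrt{u_i}\in L^2$. We show that under \eqref{A2} and \eqref{E} every weak solution obeys the entropy estimate, after which his relative entropy argument applies.

\begin{theorem}[Weak-strong uniqueness]\label{th3}
Let $\Omega\subset\R^n$, $n\ge1$, be a rectangular box, and consider \eqref{sys} with the Neumann Laplacian in place of $\pa_{xx}$. Assume \eqref{A1}, \eqref{A2} and \eqref{E}. If $v\in C^{2,1}(\overline\Omega\times[0,T])^m$ is a solution with positive components, then every weak solution on $(0,T)$ with the same initial data coincides with $v$.
\end{theorem}

\noindent\textbf{Organization of the paper.} Section \ref{sec2} constructs the pulses and proves Theorem \ref{th2}. In Section \ref{sec3} we add the catalysts and deduce Theorem \ref{th1}. Theorem \ref{th3} is proved in Section \ref{sec4}, which is independent of the construction.

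\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item We write $Q_T=\Omega\times(0,T)$, $\R_+=[0,\infty)$ and $g_\pm=\max\{\pm g,0\}$.
\item The letters $c,C$ denote positive constants and $N$ a positive integer. They may change from line to line, and may depend on all parameters fixed before.
\end{itemize}

\section{Proof of Theorem \ref{th2}}\label{sec2}

\subsection{Preliminaries}
We use the usual notion of weak solution, see \cite{Pierre10}.

\begin{definition}[Weak solutions]
A weak solution on $(0,T)$ is a vector of non-negative functions $u_i\in C([0,T];L^1(\Omega))\cap L^1(0,T;W^{1,1}(\Omega))$ with $f_i(u)\in L^1(Q_T)$ such that
\[
\iint_{Q_T}\big(-u_i\pa_t\varphi+d_i\nabla u_i\cdot\nabla\varphi\big)=\intO u_{i,0}\varphi(\cdot,0)+\iint_{Q_T}f_i(u)\varphi
\]
for all $i$ and all $\varphi\in C^\infty(\overline{Q_T})$ with $\varphi(\cdot,T)=0$.
\end{definition}

Note that only the sums $f_i(u)$, and not the individual net rates, are required to be integrable.

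In Sections \ref{sec2} and \ref{sec3} we take $L=\pi$, $T=\frac12$, $d_1=d=1-\delta$ and $d_2=d'=1+\delta$, where $0<\delta<1$. With a large integer $P$, fixed in Lemma \ref{lem-pulses}, we put
\begin{equation}\label{vars}
y=\cos x,\quad s=T-t,\quad \rho=s+\frac{y^2}8,\quad \sigma=s+y^4,\quad \vt=\Theta(\sigma):=\frac{\sigma^{1-2P}}{2P-1}.
\end{equation}
It will be important to treat the phase $\vt$ as an independent variable. Let
\[
\MM_0=\big\{(y,s,\vt)\in[-1,1]\times[0,\tfrac12]\times\R/2\pi\Z:\ \rho>0\big\}.
\]
We regard $\MM_0$ as a semialgebraic subset of $\R^4$, with \emph{coordinates} $y,s,\cos\vt,\sin\vt$. By \eqref{vars}, a smooth function on $\MM_0$ defines a function on $[0,\pi]\times[0,T)$ which satisfies the Neumann conditions. The heat operator $\pa_t-d_i\pa_{xx}$, $i=1,2$, corresponds to
\begin{gather*}
\LL_i=-D_s-d_i\big((1-y^2)D_y^2-yD_y\big),\\
D_s=\pa_s-\sigma^{-2P}\pa_\vt,\qquad D_y=\pa_y-4y^3\sigma^{-2P}\pa_\vt .
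\end{gather*}
The operators $\LL_1$ and $\LL_2$ commute, and
\begin{equation}\label{product}
\LL_i(gh)=g\LL_ih+h\LL_ig-2d_i\Gamma(g,h),\qquad \Gamma(g,h):=(1-y^2)D_yg\,D_yh .
\end{equation}

\begin{definition}[Elementary functions]\label{def-el}
A function on $\MM_0$ is elementary if it is obtained from the coordinates and real constants by finitely many sums, products and operations $g\mapsto g^\alpha$, where $\alpha\in\mathbb Q$ and $g>0$ on $\MM_0$. Given a network with elementary rate coefficients, an elementary solution is a vector of non-negative elementary functions which satisfies the equations in \eqref{sys}, \eqref{MA} on all of $\MM_0$, the heat operators being replaced by $\LL_1$ and $\LL_2$.
\end{definition}

Inequalities between elementary functions, such as \eqref{fuel}, are also meant on all of $\MM_0$. Elementary functions are real analytic and semialgebraic, and their derivatives are elementary. A continuous semialgebraic function on a closed semialgebraic set grows at most polynomially \cite[Proposition 2.6.2]{BCR}. Applying this on the graph of $1/\rho$, we find that every continuous semialgebraic function $g$ on $\MM_0$ satisfies
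\begin{equation}\label{Loj}
|g|\le C\rho^{-N},\qquad\text{and}\qquad g\ge c\rho^N\ \text{ if $g$ is everywhere positive.}
\end{equation}

The next lemma allows us to use cut-off functions.

\begin{lemma}\label{lem-approx}
Let $G$ be a polynomial in elementary functions and in functions $(g_+)^4$ with $g$ elementary. For all $N$ and $\eps>0$ there is an elementary function $\tilde G$ such that $0<\tilde G-G\le\eps\rho^N$ and $|\LL_i(\tilde G-G)|\le\eps$ on $\MM_0$ for $i=1,2$.
\end{lemma}

\begin{proof}
Replace $(g_+)^4=\frac12(g^4+g^3|g|)$ by $\frac12(g^4+g^3\sqrt{g^2+\eta^2})$, where $\eta=\eps'\rho^{N'}$. The difference is
\[
E(g,\eta)=\frac{g^3\eta^2}{2(\sqrt{g^2+\eta^2}+|g|)},\qquad |\pa_g^j(\eta\pa_\eta)^kE|\le C\eta^2|g|^{2-j}\quad(j+k\le2).
\]
By \eqref{Loj}, the resulting error in $G$ and in $\LL_iG$ is at most $C_{N'}\eta^2\rho^{-N''}$, where $N''$ does not depend on $N'$ or $\eps'$. Given $\eps''>0$, it is smaller than $\eps''\rho^{N}$ if $N'$ is large and $\eps'$ is small. Now add $\eps''\rho^N$, and choose $\eps''$ small.
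\end{proof}

\subsection{A self-similar profile with growing mass}
For $\xi=y^2/(4\tau)$ we have
\[
(\pa_\tau-d_i\pa_{yy})\big(\tau^{-\kappa}Z(\xi)\big)=\tau^{-\kappa-1}\BB_i^\kappa Z,\qquad
\BB_i^\kappa Z:=-\kappa Z-\xi Z'-d_i\big(\xi Z''+\tfrac12Z'\big).
\]
The following lemma provides a compactly supported, non-negative subsolution of \eqref{lin} with $\kappa<\frac12$. A subsolution is enough, because any surplus can be removed by the reactions $\nu=(1,0)$ and $\nu=(0,1)$.

\begin{lemma}\label{lem-profile}
There are a rational $\kappa\in(\frac14,\frac12)$, a number $\xi_0>0$, an integer $n_0\ge4$, polynomials $p_1,p_2$ which are positive on $[0,\xi_0]$, a finite set $\NN\subset\Z^2\setminus\{0\}$ and polynomials $K_\nu$ which are positive on $\R$, such that $Z_i=(\xi_0-\xi)_+^{n_0}p_i(\xi)$ satisfies
\begin{equation}\label{profile}
\BB_i^\kappa Z_i+\sum_{\nu\in\NN}\frac{K_\nu(\xi)}{(\xi_0-\xi)^2}(\nu\cdot Z)\nu_i\le-c(\xi_0-\xi)^{n_0-2}\quad\text{on }[0,\xi_0),\quad i=1,2.
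\end{equation}
\end{lemma}

\begin{proof}
We first look for $Z$ with $\sum_iZ_i\BB_i^\kappa Z_i<0$. Write $Z_i=\phi\,\omega_i$ with $\omega_1^2+\omega_2^2=1$, and set $a=\sum_id_i\omega_i^2$, $q=-\phi'/\phi$ and $b=aq$. Since $\sum_id_i\omega_i\omega_i''=\frac12a''-\sum_id_i(\omega_i')^2$, a direct computation gives
\begin{equation}\label{J}
J:=\phi^{-2}\sum_iZ_i\BB_i^\kappa Z_i=\frac12-\kappa-(b-1)\Big(\xi q-\frac12\Big)+\xi b'-\frac{\xi a''}2-\frac{a'}4+\xi\sum_id_i(\omega_i')^2 .
\end{equation}
For a small rational $\eps>0$ and a large $\xi_0$ we choose
\[
\kappa=\frac12-\frac\eps4,\qquad a=1-\frac{576\,\eps}{12+\xi},\qquad b=\frac{1+\eps}{1-\xi/\xi_0}.
\]
This corresponds to the positive functions $\omega_i$ with $\omega_1^2=\frac12+\frac{1-a}{2\delta}$ and $\omega_2^2=\frac12-\frac{1-a}{2\delta}$; here we use $\delta>0$. The last term in \eqref{J} is at most $C\eps^2$. With $\zeta=\xi/12$,
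\[
\frac{\xi a''}2+\frac{a'}4=\eps\,\frac{1-3\zeta}{(1+\zeta)^3}\ge\eps(1-6\zeta)=\eps\Big(1-\frac\xi2\Big).
\]
Moreover $q\ge b\ge1+\eps$ and $b'\le b^2/\xi_0$. Therefore
\[
J\le-\frac{3\eps}4+\frac{\eps\xi}2-(b-1)\Big(\xi b-\frac12\Big)+\frac{\xi b^2}{\xi_0}+C\eps^2,
\]
with $C$ depending only on $\delta$. For $\xi\le2$ we have $b=1+\eps+O(1/\xi_0)$, and so $J\le-\frac\eps4+C\eps^2+C/\xi_0$. For $\xi\ge2$ we use $\xi b-\frac12\ge\frac34\xi b$ and $b-1\ge\frac{\eps}{1+\eps}b$ to get
\[
J\le-\frac{3\eps}4+C\eps^2-\xi b^2\Big(\frac{3\eps}{4(1+\eps)}-\frac\eps2-\frac1{\xi_0}\Big).
\]
We fix $\eps$ small and then $\xi_0$ large, so that $J\le-c(\xi_0-\xi)^{-2}$ on $[0,\xi_0)$. We can also arrange that $n_0=(1+\eps)\xi_0/a(\xi_0)$ is an integer and $n_0\ge4$. Then $q-n_0/(\xi_0-\xi)$ is smooth on $[0,\xi_0]$. Taking $\phi=\exp(-\int_0^\xi q)$, we obtain
\[
Z_i=(\xi_0-\xi)^{n_0}p_i,\qquad \BB_i^\kappa Z_i=(\xi_0-\xi)^{n_0-2}g_i,
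\]
where $p_i>0$ and $g_i$ are smooth on $[0,\xi_0]$, and $p\cdot g=(\xi_0-\xi)^2|p|^2J\le-c$. This inequality is stable under small $C^2$-perturbations of $p$, so we may replace $p_1,p_2$ by polynomials.

Choose $c_1>0$ such that $v=-g-2c_1(1,1)$ satisfies $p\cdot v>0$ on $[0,\xi_0]$. For each $\xi$, the vector $v(\xi)$ lies in the interior of a cone spanned by two integer vectors $\nu$ with $\nu\cdot p(\xi)>0$, and the same two vectors work near $\xi$. A partition of unity yields a finite set $\NN$ and continuous functions $K_\nu\ge0$ with $v=\sum_\nu K_\nu(\nu\cdot p)\nu$. Approximate each $K_\nu$ uniformly by the square of a polynomial plus a positive constant. Then $g_i+\sum_\nu K_\nu(\nu\cdot p)\nu_i\le-c_1$, which is \eqref{profile}.
\end{proof}

\subsection{A sequence of pulses}
The deviation $z_i$ will be carried by two species $A_i=1+z_i$ and $B_i=1-z_i$ with diffusion coefficient $d_i$. To $\nu\in\NN$ we associate the reaction
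\begin{equation}\label{Rnu}
\sum_{i=1}^2\big((\nu_i)_+A_i+(\nu_i)_-B_i\big)\rev\sum_{i=1}^2\big((\nu_i)_+B_i+(\nu_i)_-A_i\big).
\end{equation}
It changes $A_i$ by $-\nu_i$ and $B_i$ by $\nu_i$. With $\mu_{A_i}=\mu_{B_i}=0$, its term $R_r$ in \eqref{MA} is an odd polynomial in $z$, of the form
\begin{equation}\label{cubic}
R_\nu(z)=2\,\nu\cdot z+O(|z|^3).
\end{equation}
In the next lemma, $Y$ records the fuel spent on the pulses. The point is that it stays bounded.

\begin{lemma}\label{lem-pulses}
If $P$ is large, there are positive elementary functions $z_1,z_2,Y$ and $k_\nu$, $\nu\in\NN$, such that $z_i<\frac1{10}$, $Y<1$, $\inf\LL_1Y>0$ and
\begin{equation}\label{pulse-ineq}
\LL_iz_i+\sum_{\nu\in\NN}k_\nu R_\nu(z)\nu_i<\frac12\LL_1Y\quad\text{on }\MM_0,\quad i=1,2.
\end{equation}
Moreover, for $t$ close to $T$, the total variation of $\intO z_1\,dx$ on $[0,t]$ is at least $(T-t)^{-N_*}$.
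\end{lemma}

\begin{proof}
\emph{Step 1: definition of the pulses.} Fix a rational $\kappa'\in(\kappa,\frac12)$ and an integer $P$ with
\begin{equation}\label{P}
P(1-\kappa/\kappa')>N_*+1 .
\end{equation}
Let $H(\xi)=(d_1n_1+\xi)^{-n_1}$ with a large integer $n_1\ge2$. For $q=-H'/H=(d_1+\xi/n_1)^{-1}$ we have $d_1q\le1$, and hence
\begin{equation}\label{super}
\frac{\BB_1^{\kappa'}H}H=\frac12-\kappa'+\frac{\xi q}{n_1}\Big(\xi q-\frac12-d_1q\Big)\ge\frac12-\kappa'-\frac1{n_1}>0 .
\end{equation}
Let $\Psi(g)=\frac1{24}\sum_{j=0}^4(-1)^j\binom4j(g-1-j)_+^4$. This is the primitive of a cubic B-spline, so it is non-decreasing, vanishes for $g\le1$ and equals one for $g\ge5$. With a small $\eps_1>0$ we set
\begin{gather*}
\ell=\sigma^P,\qquad \tau_0=\ell^{2+1/\kappa'},\qquad \theta=\ell^2\sin\vt,\qquad \tau=(\theta^2+\tau_0^4)^{1/2},\qquad \xi=\frac{y^2}{4\tau},\\
\chi_0=\Psi\Big(\frac\theta{\tau_0}\Big),\qquad \chi_1=\Psi\Big(6-\frac{1-\cos\vt}{\eps_1}\Big),\qquad \chi=\chi_0\chi_1,
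\end{gather*}
and
\[
\hat z_i=\chi\Big(\frac{\tau_0}\tau\Big)^\kappa Z_i(\xi),\qquad
Y_1=\chi\Big(\frac{\tau_0}\tau\Big)^{\kappa'}H(\xi),\qquad
k_\nu=\frac{K_\nu(\xi)}{2\tau\big((\xi_0-\xi)^2+\tau\big)} .
\]
Thus there is one pulse in each period of $\vt$. Its age is $\tau$; it is created at $\tau\sim\tau_0$ and removed at $\tau\sim\ell^2$. The $k_\nu$ are positive and elementary. On the support of $\chi$ we have
\[
\tau_0\le\theta\le\tau\le C\ell^2,\qquad \cos\vt\ge1-5\eps_1 .
\]
In particular, $\hat z_i$ and $Y_1$ are bounded.

In Steps 2 and 3 all estimates allow an additive constant. The set $\MM_0\cap\{\sigma\ge\sigma_0\}$ is compact for every $\sigma_0>0$, so we may assume there that $\sigma$ is as small as we wish.

\emph{Step 2: reduction to the flat heat operator.} We use $(y,\sigma,\vt)$ as variables and write $\dot G=-D_sG$. Then $\dot\sigma=-1$, $\dot\vt=\ell^{-2}$ and $D_yG=G_y-4y^3\dot G$, where $G_y$ is taken at fixed $\sigma$ and $\vt$. Consequently
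\[
|\LL_iG-(\dot G-d_iG_{yy})|\le C\big(|yG_y|+y^2|G_{yy}|+y^2|\dot G|+|y^3\dot G_y|+y^4|\ddot G|\big).
\]
On the support of $\chi$, as $\sigma\to0$,
\begin{equation}\label{clock}
\dot\theta=\cos\vt+o(1),\qquad \dot\tau=\cos\vt+o(1),\qquad \tau\dot\tau_0/\tau_0=o(1),
\end{equation}
and the $k$-th dot derivatives of $\chi$, $\log\tau$ and $\log\tau_0$ are $O(\tau^{-k})$ for $k=1,2$. Also $y^2/\tau=4\xi$ and $y\pa_y=2\xi\pa_\xi$, and the functions $(1+\xi)^2\xi^j(|Z_i^{(j)}|+|H^{(j)}|)$ are bounded for $j\le2$. It follows that
\begin{equation}\label{flat}
\LL_iG=\dot G-d_iG_{yy}+O(1)
\end{equation}
for $G=\hat z_i$ and $G=Y_1$. Direct differentiation shows that \eqref{flat} also holds for $Y_2=-(y^2+\ell^2)^{1/2}$. Since $\dot Y_2\ge0$, this gives
\begin{equation}\label{Y2}
\LL_1Y_2\ge d_1\ell^2(y^2+\ell^2)^{-3/2}-C .
\end{equation}

\emph{Step 3: the differential inequalities.} By \eqref{clock} we have $\dot\chi_0\chi_1\ge0$, and $\chi_0\dot\chi_1\le0$ because $\sin\vt>0$ on the support of $\chi_0$. Put
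\[
\Xi=\Big(\dot\chi_0\chi_1+\frac\chi\tau\Big)\Big(\frac{\tau_0}\tau\Big)^{\kappa'}H(\xi).
\]
We compute
\begin{equation}\label{zdot}
\dot{\hat z}_i-d_i(\hat z_i)_{yy}=\Big(\frac{\tau_0}\tau\Big)^\kappa\Big\{\dot\chi Z_i+\frac\chi\tau\Big[\BB_i^\kappa Z_i+(1-\dot\tau)(\kappa Z_i+\xi Z_i')+\kappa\frac{\tau\dot\tau_0}{\tau_0}Z_i\Big]\Big\}.
\end{equation}
Where $\dot\chi_0\ne0$, the quotient $\tau_0/\tau$ is bounded below. Since $Z_i\le CH$, the term containing $\dot\chi$ is at most $C\Xi$. The last two terms in the square bracket are bounded by $C\eps_1(\xi_0-\xi)_+^{n_0-2}$, with $C$ independent of $\eps_1$. For small $\eps_1$ they are absorbed by the right-hand side of \eqref{profile}. Next, for $\xi<\xi_0$ we have
\[
\Big|2k_\nu-\frac{K_\nu(\xi)}{\tau(\xi_0-\xi)^2}\Big|\,|\hat z|\le\frac{C|\hat z|}{(\xi_0-\xi)^4}\le C,\qquad
k_\nu|\hat z|^3\le C\frac\chi\tau\Big(\frac{\tau_0}\tau\Big)^{3\kappa}\le C\Xi,
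\]
because $n_0\ge4$ and $3\kappa>\kappa'$. Combining these bounds with \eqref{profile}, \eqref{cubic} and \eqref{flat}, we obtain, uniformly in $a\in(0,1]$,
\begin{equation}\label{Ei}
E_i:=\LL_i\hat z_i+\frac1a\sum_\nu k_\nu R_\nu(a\hat z)\nu_i\le C\Xi+C .
\end{equation}

The identity \eqref{zdot} holds for $Y_1$ with $(\kappa',H)$ in place of $(\kappa,Z_1)$. Using \eqref{super} and $|\xi H'|\le n_1H$, we get for small $\eps_1$
\[
\LL_1Y_1\ge c\,\Xi+\chi_0\dot\chi_1\Big(\frac{\tau_0}\tau\Big)^{\kappa'}H(\xi)-C .
\]
We now fix $\eps_1$. Where $\chi_0\dot\chi_1\ne0$, we have $c\ell^2\le\tau\le C\ell^2$, $|\dot\chi_1|\le C\ell^{-2}$ and $(\tau_0/\tau)^{\kappa'}\le C\ell$. So the middle term is at least $-C\ell^2(y^2+\ell^2)^{-3/2}$. By \eqref{Y2},
\[
\LL_1(Y_1+C_1Y_2)\ge c\,\Xi-C
\]
for large $C_1$. In view of \eqref{Ei}, for suitable constants $C_2$ and $C_3$ the function
\[
\hat Y=C_2(Y_1+C_1Y_2)+C_3(1-s)
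\]
is positive and bounded, and $\frac12\LL_1\hat Y\ge1+\max\{0,E_1,E_2\}$ on $\MM_0$ for all $a\in(0,1]$.

Fix $a$ so small that $a\hat z_i\le\frac1{20}$ and $a\hat Y\le\frac12$. Let $z_i$ and $Y$ be elementary approximations of $a\hat z_i$ and $a\hat Y$ given by Lemma \ref{lem-approx}. They are positive. Since $k_\nu\le C\rho^{-N}$, sufficiently accurate approximations satisfy \eqref{pulse-ineq} and the other asserted bounds.

\emph{Step 4: the total variation.} We now put $\vt=\Theta(\sigma)$. On the support of $\hat z_1$ we have $|y|\le C(s+y^4)^P$. Choose a small $y_0>0$ and let $I=\{x\in\Omega:|\cos x|\le y_0\}$. Then $|y|\le Cs^P$ on the part of the support which lies in $I$, while $\LL_1\hat z_1$ is bounded outside $I$. Hence, for small $s$,
\[
\frac d{dt}\intO z_1\,dx=\intO\LL_1z_1\,dx=aM'(t)+O(1),\qquad M(t):=\int_I\hat z_1\,dx .
\]
For $|y|\le Cs^P$ we have $\sigma=s(1+o(1))$ and $|\Theta(\sigma)-\Theta(s)|\le y^4s^{-2P}=o(1)$. Thus $M(t)=0$ when $\Theta(s)\in\pi+2\pi\Z$. Let $\vt_1\in(0,\frac\pi2)$ satisfy $1-\cos\vt_1=\eps_1/2$. When $\Theta(s)\in\vt_1+2\pi\Z$, we have $\chi=1$ in this region and $\tau$ is comparable to $s^{2P}$, so that
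\[
M(t)\ge c\,s^{P\kappa/\kappa'}s^P .
\]
Between the times $T-2s$ and $T-s$ the phase runs through at least $cs^{1-2P}$ periods. The variation of $M$ on this interval is therefore at least $cs^{1-P(1-\kappa/\kappa')}$, and the claim follows from \eqref{P}.
\end{proof}

\subsection{The network}
It remains to produce the unbounded species $F$. As in the examples of Pierre and Schmitt \cite{PS1,PS2}, we prescribe an explicit, nearly self-similar solution and read off the reaction terms.

\begin{proof}[\textbf{Proof of Theorem \ref{th2}}]
Let $0<\gamma\le\frac14$ and $\psi=(y^2-2s)\rho^{-\gamma}$. Since $\LL_i(y^2-2s)=2(1-d_i)+4d_iy^2$, formula \eqref{product} shows that both $\LL_1\psi$ and $-\LL_2\psi$ have the form
\[
(2\delta+O(\gamma))\rho^{-\gamma}+O(1).
\]
Each derivative of $\psi$ in $s$ costs a factor $\rho^{-1}$, and each derivative in $y$ a factor $\rho^{-1/2}$. Hence $|\LL_1\LL_2\psi|\le C\rho^{-\gamma-1}$. From $\pa_{xx}\rho\ge-\frac14$ and $(\pa_x\rho)^2\le\frac12\rho$ we also get
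\[
\LL_1\rho^{-\gamma}=\gamma\rho^{-\gamma-1}\Big(1+d_1\pa_{xx}\rho-d_1(\gamma+1)\frac{(\pa_x\rho)^2}\rho\Big)\ge\frac\gamma8\rho^{-\gamma-1}.
\]
Take $z_i,Y,k_\nu$ from Lemma \ref{lem-pulses}, and define $A_i=1+z_i$, $B_i=1-z_i$,
\[
W=\tfrac\delta2\rho^{-\gamma},\qquad V=\LL_1\psi+C_0,\qquad F=-\LL_2\psi+C_0-W-Y .
\]
For small $\gamma$ and large $C_0$, the functions $F,V,W$ lie between positive multiples of $\rho^{-\gamma}$, and $F>2$. This gives \eqref{upper} and \eqref{fuel}. The species $A_2,B_2,V$ have the diffusion coefficient $d_2$, and the others have $d_1$. By construction,
\begin{equation}\label{cons}
\LL_1(F+W+Y)+\LL_2V=0 .
\end{equation}

Fix an integer $l$ with $l\LL_1W>|\LL_2V|$. The network consists of the reactions \eqref{Rnu}, with coefficients $k_\nu$, and of the following reactions, for which we prescribe the net rates:
\[
\begin{array}{ll}
(l+1)F\rev lV+W, & \big((l+1)\LL_1W+\LL_2V\big)/(2l+1),\\[3pt]
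(l+1)V\rev lF+W, & \big(l\LL_1W-\LL_2V\big)/(2l+1),\\[3pt]
F\rev Y, & \frac12\LL_1Y,\\[3pt]
F+B_1+B_2\rev Y+A_1+A_2,\qquad & \frac12\LL_1Y,\\[3pt]
A_i\rev B_i\quad(i=1,2), & \frac12\LL_1Y-\LL_iz_i-\sum_\nu k_\nu R_\nu(z)\nu_i .
\end{array}
\]
All prescribed rates are positive and elementary. The equations for $W,V,Y,A_i,B_i$ hold by inspection, and the equation for $F$ follows from \eqref{cons}.

Let $\mu_W$ be very negative and let all other $\mu_j$ be zero. For the listed reactions, the terms $R_r$ are
\begin{gather*}
F^{l+1}-e^{\mu_W}V^lW,\qquad V^{l+1}-e^{\mu_W}F^lW,\qquad F-Y,\\
FB_1B_2-YA_1A_2,\qquad 2z_i ,
\end{gather*}
and they are positive. We define $k_r$ as the prescribed net rate divided by $R_r$. Finally, \eqref{lower} holds for $u_1=A_1$ by Lemma \ref{lem-pulses}, since $\intO f_1\,dx=\frac d{dt}\intO z_1\,dx$.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sec3}

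A polynomial identity which holds along our solution also holds on its Zariski closure, and there the functions $k_r$ need not be positive. If $k_r$ is to be a polynomial with non-negative coefficients in the concentrations, then the unwanted points must be excluded by the sign of some concentration. We therefore begin by describing a neighbourhood of $\MM_0$ by three inequalities, whose left-hand sides will later become species.

\subsection{Enlarging the domain}
Fix formulas for the finitely many elementary functions in Theorem \ref{th2}. Let $\mathscr U\subset\R^2\times\R/2\pi\Z$ be the set on which these formulas are defined, with all bases of rational powers positive, on which $\rho$, $\sigma$, all $u_i$, all $k_r$ and $j_0-\frac12\inf_{\MM_0}j_0$ are positive, and on which \eqref{fuel} holds. It is an open semialgebraic set containing $\MM_0$. By \eqref{Loj}, a point of $\MM_0$ has distance at least $c\rho^N$ from its complement. Set
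\[
b_1=s+\eps y^{2J},\qquad b_2=1+\frac\eps J-y^2,\qquad b_3=\frac12+\eps-s,
\]
where $\eps>0$ is small and the integer $J$ satisfies $J\ge N$ and $2d_1J\eps>1$. Let
\[
\MM=\{(y,s,\vt):\ b_1\ge0,\ b_2\ge0,\ b_3\ge0,\ \rho>0\}\supset\MM_0 .
\]
On $\MM$ we have $y^{2J}\le2$. A point of $\MM$ with $|y|\le1$ and $s<0$ lies within $\eps y^{2N}$ of $(y,0,\vt)\in\MM_0$. Any other point of $\MM\setminus\MM_0$ lies within $3\eps$ of a point of $\MM_0$ at which $\rho\ge\frac18$. So for small $\eps$ the set $\MM$ is contained in the component of $\mathscr U$ which contains $\MM_0$. By analyticity, the equations of Theorem \ref{th2} hold on $\MM$.

\textbf{From now on, elementary functions and solutions are defined with $\MM$ in place of $\MM_0$.} The set $\{b_1,b_2,b_3\ge0\}$ is compact, and on it $0\le\rho<1$ and all coordinates are smaller than $\frac32$ in modulus. Hence \eqref{Loj} holds on $\MM$. By \eqref{fuel}, it also holds with $F$ in place of $\rho^{-1}$. We shall use the following property of $b=b_1,b_2,b_3$:
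\begin{equation}\label{nonchar}
\LL_1b>0\quad\text{at all points of $\MM$ where}\quad b=\Gamma(b,b)=0 .
\end{equation}
Indeed, $\LL_1b_3=1$, and for $b_2$ there are no such points. For $b_1$ they satisfy $y=\pm1$, and there $\LL_1b_1=-1+2d_1J\eps$.

\subsection{Certificates of positivity}
A \emph{semiring} in a commutative $\R$-algebra $\sA$ is a subset $\sS\supset\R_+$ which is closed under sums and products. We write $a\preceq a'$ if $a'-a\in\sS$. This relation is transitive, and it is preserved under addition and under multiplication by elements of $\sS$. The identity
\begin{equation}\label{ring}
2(AA'\pm aa')=(A+a)(A'\pm a')+(A-a)(A'\mp a')
\end{equation}
shows that $\pm a\preceq A$ and $\pm a'\preceq A'$ imply $\pm aa'\preceq AA'$.

By a \emph{character} we mean an $\R$-algebra homomorphism $\sA\to\R$ which is non-negative on $\sS$. Suppose that every character is positive at a given $a\in\sA$. We use two classical results.
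\begin{enumerate}[label=(P\theenumi),ref=P\theenumi]
\item\label{P1} (Krivine \cite{Krivine}; see \cite[Section 5.4]{Marshall}) If for each $g\in\sA$ there is a constant $C$ with $g\preceq C$, then $a\in\sS$.
\item\label{P2} (Positivstellensatz \cite{Krivine,Stengle}; see \cite[Section 4.4]{BCR}) If $\sA$ is a finitely generated algebra and $\sS$ is generated by $\R_+$ and finitely many elements, then $ga=1+\sum_jp_jg_j^2$ for some $g,g_j\in\sA$ and $p_j\in\sS$.
\end{enumerate}

For a finite set $\Phi$ of positive elementary functions containing $\rho$ and $\rho^{-1}$, let $\sS(\Phi)$ be the semiring of functions on $\MM$ generated by $\Phi$ and $b_1,b_2,b_3$. Let $\sA(\Phi)=\sS(\Phi)-\sS(\Phi)$ be the algebra which they generate. We call $\Phi$ \emph{good} if:
\begin{enumerate}[label=(G\theenumi),ref=G\theenumi]
\item\label{G1} $\sA(\Phi)$ contains the coordinates and is stable under $\pa_y,\pa_s,\pa_\vt$;
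\item\label{G2} every character is the evaluation at a point of $\MM$;
\item\label{G3} for every $a\in\sA(\Phi)$ there are $C,N$ with $\pm a\preceq C\rho^{-N}$, and $\rho\preceq1$;
\item\label{G4} for every $\phi\in\Phi$ there are $c,N$ with $c\rho^N\preceq\phi$.
\end{enumerate}

\begin{lemma}\label{lem-good}
Every finite set of positive elementary functions is contained in a good set.
\end{lemma}

\begin{proof}
Once $\rho\preceq1$ is known, it suffices by \eqref{ring} to check \eqref{G3} on generators of the algebra. If $\phi$ and $\phi^{-1}$ both belong to $\Phi$, then \eqref{G4} for $\phi$ follows by multiplying $\phi^{-1}\preceq C\rho^{-N}$ by $\phi\rho^N$.

Let $\Phi_0$ consist of $\rho$, $\rho^{-1}$ and the functions $2\pm g$, where $g$ runs through the four coordinates. Apply \eqref{P1} in the algebra generated by the coordinates, with the semiring generated by the $2\pm g$ and $b_1,b_2,b_3$. Its characters are the points of $\{b_1,b_2,b_3\ge0\}$. We obtain $\pm g\preceq\frac32$ and $\rho\preceq1$, and it follows that $\Phi_0$ is good.

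We now describe three ways to enlarge a good set $\Phi$. Each of them adjoins to the algebra only inverses and roots of positive functions, and a root is placed in $\Phi$ together with its inverse. So the chain rule preserves \eqref{G1}. The value of a character on the new generators is determined by its values on the old ones, which preserves \eqref{G2}. Only \eqref{G3} and \eqref{G4} have to be checked.

\emph{(a) If $g\in\sA(\Phi)$, some good set contains $\Phi$ and $1+g^2$.} Put $p=\frac{1-g^2}{1+g^2}$ and $q=\frac{2g}{1+g^2}$, and add $2\pm p$ and $2\pm q$ to $\Phi$. The new algebra is obtained by adjoining $(1+g^2)^{-1}=\frac12(1+p)$, and \eqref{G3} is clear. Since $p^2+q^2=1$, \eqref{P1} in $\R[p,q]$ gives $\pm p,\pm q\preceq\frac32$, which implies \eqref{G4}. Now add $(1+g^2)^{\pm1}$. This does not change the algebra, so the set stays good.

\emph{(b) If $a\in\sA(\Phi)$ is positive on $\MM$, some good set contains $\Phi$ and $a^{\pm1}$.} By \eqref{G2} and \eqref{P2} we have $ga=1+\sum_jp_jg_j^2$. By \eqref{G3} there is $\eta=c\rho^N$ with $\eta^2\sum_jp_j\preceq\frac12$. Using (a), we may assume that all $1+(g_j/\eta)^2$ belong to $\Phi$. Then
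\[
ga-\frac12=\Big(\frac12-\eta^2\sum_jp_j\Big)+\sum_jp_j\eta^2\big(1+(g_j/\eta)^2\big)\in\sS(\Phi).
\]
After adding $a^{\pm1}$ we get $0\preceq a^{-1}\preceq2g\preceq C\rho^{-N}$, as required.

\emph{(c) If $a^{\pm1}\in\Phi$ and $k\ge2$ is an integer, some good set contains $\Phi$ and $a^{\pm1/k}$.} Let $w=a^{1/k}$, choose $A=C\rho^{-N}$ with $a\preceq A^k$, and put $v=\sum_{j=0}^{k-1}A^jw^{k-1-j}$. Add $w^{\pm1}$ and $v^{\pm1}$. Then $A-w=v^{-1}(A^k-a)$ belongs to the semiring. So \eqref{G3} holds for $w$, and therefore for $v$ and $w^{-1}=w^{k-1}a^{-1}$. It holds for $v^{-1}$ because $A^{k-1}\preceq v$.

By (b), (c) and induction on the defining formula, any good set can be enlarged so that its algebra contains a given elementary function. If that function is positive, one more application of (b) puts it into the set.
\end{proof}

\subsection{Adding new species}
The next lemma adds prescribed small concentrations to a solution without changing the old ones. The fuel which they need is diverted from the reaction $F\rev Y$.

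\begin{lemma}\label{lem-add}
Consider a network with positive elementary rate coefficients and an elementary solution. Assume that it contains the reaction $F\rev Y$, with $\mu_F=\mu_Y=0$ and net rate $j_0$. Let $\sS$ be a semiring of non-negative elementary functions which contains
\begin{equation}\label{list}
F^{-1},\quad F-2,\quad Y,\quad 1-Y,\quad (F-Y)^{-1},\quad j_0-\eps_0
\end{equation}
for some constant $\eps_0>0$. Let $\mathcal E\subset\sS$ be finite, and suppose that for each $e\in\mathcal E$ there is $h=C_0F^{N_0}$, with $C_0\ge1$ and $N_0\in\Z_+$, such that
\begin{equation}\label{hyp}
cF^{-N}\preceq\LL_1e+he\preceq C,\qquad he\preceq C .
\end{equation}
Then for every large integer $K$ the old concentrations, together with the new concentrations
\[
U_e=K^{-2}e,\qquad \bar U_e=1-U_e\ge\tfrac12\qquad(e\in\mathcal E),
\]
form an elementary solution of a larger network \eqref{network}. The new species have diffusion coefficient $d_1$ and $\mu=0$. The coefficients of the new reactions and the new coefficient of $F\rev Y$ are positive and belong to $\sS$. All other coefficients are unchanged, and the new net rate of $F\rev Y$ is at least $\eps_0/2$.
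\end{lemma}

\begin{proof}
In this proof the constants do not depend on $K$. Fix $e$ and drop it from the notation. Put
\[
j=h\big(U-(Y/F)^K\bar U\big),\qquad G=\LL_1U+j .
\]
We add three reactions, with the following coefficients:
\[
\begin{array}{ll}
U+KF\rev\bar U+KY, & hF^{-K},\\[4pt]
\bar U\rev U, & G\Big(1-2U\dfrac{F+Y}{F-Y}\Big),\\[9pt]
U+\bar U+F\rev 2U+Y,\qquad & \dfrac{4G}{F-Y}.
\end{array}
\]
The first has net rate $j$. The net rates $j'$ and $j''$ of the other two add up to $G$, because $U+\bar U=1$ implies
\[
\Big(1-2U\frac{F+Y}{F-Y}\Big)(\bar U-U)+\frac{4U(\bar UF-UY)}{F-Y}=1 .
\]
Thus $U$ is produced at the rate $G-j=\LL_1U$, and the equations for $U$ and $\bar U$ hold.

From \eqref{list} we get $F^{-1}\preceq\frac12$, $1\preceq h$ and $\frac{F+Y}{F-Y}\preceq3$. Hence $0\preceq U\preceq hU\preceq CK^{-2}$. For large $K$ it follows that
\[
\tfrac12\preceq1-2U\frac{F+Y}{F-Y},\qquad 0\preceq\bar U-U,\qquad
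0\preceq h(Y/F)^K\bar U\preceq C2^{-K}F^{-N}.
\]
Together with \eqref{hyp} this yields
\[
(cK^{-2}-C2^{-K})F^{-N}\preceq G\preceq CK^{-2},\qquad j\preceq CK^{-2}.
\]
So for large $K$ the three coefficients are positive and belong to $\sS$. Moreover $j'\in\sS$, and therefore $j''\preceq G$.

Apart from their effect on the new species, the new reactions only convert $F$ into $Y$, at the total rate
\[
j_*=\sum_{e\in\mathcal E}(Kj_e+j_e'')\preceq C/K .
\]
Take $K$ so large that $C/K\le\eps_0/2$, and give $F\rev Y$ the coefficient $(j_0-j_*)/(F-Y)$. It is positive and belongs to $\sS$. The total rate of conversion of $F$ into $Y$ is as before, so all old equations remain valid.
\end{proof}

We first apply this lemma to the functions which define $\MM$.

\begin{lemma}\label{lem-cut}
Let $\sS$ be the semiring of all non-negative elementary functions, and let $b\in\{b_1,b_2,b_3\}$. There is a positive elementary function $w$ such that $e=wb$ satisfies \eqref{hyp}.
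\end{lemma}

\begin{proof}
Here $\preceq$ is the pointwise order. Write $\Gamma=\Gamma(b,b)$. By \eqref{nonchar} the function $(\LL_1b)_++\Gamma^2+b$ is positive on $\MM$, so it is bounded below by some $cF^{-N}$. Distinguishing whether $\LL_1b$ or $\Gamma^2+b$ exceeds half of this bound, we find $c_1,C_1,N$ such that
\begin{equation}\label{cut1}
\LL_1b+C_1F^N(\Gamma^2+b)\ge2c_1F^{-N}.
\end{equation}
After increasing $N$ we also have $|\Gamma(b,F)|/F\le CF^N|\Gamma|^{1/2}$. Keep this $N$ fixed. By Young's inequality, for each $M$ there is $C_M$ with
\begin{equation}\label{cut2}
2d_1M\frac{|\Gamma(b,F)|}F\le c_1F^{-N}+C_MF^{7N}\Gamma^2 .
\end{equation}
For $\lambda>0$ and an integer $M$, set
\[
g=\lambda F^{7N}\Gamma b,\qquad w=F^{-M}(1-g+g^2)\ge\tfrac34F^{-M},\qquad e=wb .
\]
Using \eqref{product} and collecting all terms which contain a factor $b$, we obtain
\[
F^M\LL_1e=\LL_1b+2d_1\lambda F^{7N}\Gamma^2+2d_1M\frac{\Gamma(b,F)}F+bE,
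\]
where $E$ is a polynomial in $(\lambda,M)$ with elementary coefficients. So there is $N_1\ge N$, \emph{independent of $\lambda$ and $M$}, such that
\[
|E|+F^M|\LL_1e|+F^Me\le C_{\lambda,M}F^{N_1}.
\]
Choose $M=2N_1$, then $\lambda$ with $2d_1\lambda\ge C_1+C_M$, and finally $h=C_0F^{N_1}$ with $C_0\ge1$ and $\frac34C_0\ge C_1+C_{\lambda,M}$. Then $he$ and $\LL_1e$ are bounded. By \eqref{cut1} and \eqref{cut2} we have $F^M(\LL_1e+he)\ge c_1F^{-N}$.
\end{proof}

We can now prove the main result.

\begin{proof}[\textbf{Proof of Theorem \ref{th1}}]
A linear change of the variables $x$ and $t$ reduces the problem to $L=\pi$ and $d+d'=2$; the constant which it introduces in \eqref{lower} is harmless since $N_*$ is arbitrary. We may also decrease $\gamma$. We start from the solution of Theorem \ref{th2}, extended to $\MM$, and enlarge the network twice.

\emph{First enlargement.} By Lemmas \ref{lem-cut} and \ref{lem-add}, we can add six species, among which are $U_l=\tilde w_lb_l$, $l=1,2,3$, with $\tilde w_l$ positive and elementary. All rate coefficients of the resulting network are positive elementary functions on $\MM$. The net rate $j_0$ of $F\rev Y$ still satisfies $j_0>\eps_0$ for some constant $\eps_0>0$.

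\emph{Second enlargement.} Choose $C,N$ with $CF^N>\rho^{-1}$ on $\MM$. By Lemma \ref{lem-good} there is a good set $\Phi$ which contains all rate coefficients of the present network, the functions \eqref{list}, and
\[
\tilde w_1^{-1},\quad\tilde w_2^{-1},\quad\tilde w_3^{-1},\quad \sigma^{-1},\quad CF^N-\rho^{-1}.
\]
Let $\sS=\sS(\Phi)$. Since $\rho^{-1}\preceq CF^N$, the bounds in \eqref{G3} and \eqref{G4} hold with $F$ in place of $\rho^{-1}$. Since $\sigma^{-1}\in\Phi$, the algebra $\sA(\Phi)$ is stable under $D_s$ and $D_y$. For $\phi\in\Phi$ put $e=F^{-M}\phi$. By \eqref{product},
\[
\LL_1e=F^{-M}(a_0+Ma_1+M^2a_2)
\]
with $a_0,a_1,a_2\in\sA(\Phi)$ independent of $M$. So there is $N$, independent of $M$ and of $\phi\in\Phi$, such that
\[
cF^{-N}\preceq\phi\preceq CF^N,\qquad \pm\LL_1e\preceq C_MF^{N-M}.
\]
Take $M=3N$ and $h=C_0F^{2N}$ with $C_0\ge1$ and $cC_0>C_M$. Then \eqref{hyp} holds in the order of $\sS$. By Lemma \ref{lem-add} we can add the species $U_\phi=K^{-2}F^{-M}\phi$ and $\bar U_\phi=1-U_\phi$ for all $\phi\in\Phi$. Now \emph{every} rate coefficient, old or new, is positive and belongs to $\sS$.

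\emph{Constant rate coefficients.} Each generator of $\sS$ is a positive multiple of a monomial in the concentrations, because
\[
\phi=K^2F^MU_\phi\quad(\phi\in\Phi),\qquad b_l=\tilde w_l^{-1}U_l,\qquad \tilde w_l^{-1}\in\Phi .
\]
Hence, along our solution, each coefficient is a finite sum
\[
k_r=\sum_\lambda k_{r,\lambda}\prod_j(e^{\mu_j}u_j)^{\lambda_j},\qquad \lambda\in\Z_+^m,
\]
with constants $k_{r,\lambda}>0$. Replace the reaction with vectors $(\alpha^r,\beta^r)$ by the reactions with vectors $(\alpha^r+\lambda,\beta^r+\lambda)$ and rate constants $k_{r,\lambda}$. They preserve the number of molecules, they have the same vector $\beta^r-\alpha^r$, and their net rates add up to $k_rR_r(u)$. We have thus obtained a system of the form \eqref{network}, \eqref{MA} with constant coefficients.

After the substitution \eqref{vars}, the concentrations form a real analytic solution of \eqref{sys} on $[0,\pi]\times[0,T)$. They are positive, since $b_1,b_2,b_3>0$ there. The eight original concentrations are unchanged and the others are bounded by one, so \eqref{upper} and \eqref{lower} still hold.

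Finally, suppose that $\tilde u$ is a weak solution on $(0,T)$ with the same initial data. By Theorem \ref{th3}, $\tilde u=u$ on $(0,T')$ for every $T'<T$. Then $f_1(u)=f_1(\tilde u)\in L^1(Q_T)$, which contradicts \eqref{lower}.
\end{proof}

\section{Weak-strong uniqueness}\label{sec4}

\subsection{The entropy estimate for weak solutions}
Let $u$ be a weak solution with the initial data of $v$. We recall a standard fact about the heat equation with $L^1$-data \cite{BM,Porretta}. If the right-hand side is approximated in $L^1(Q_T)$ by smooth functions, then the solutions converge in $C([0,T];L^1(\Omega))$, and their truncations at any fixed height converge strongly in $L^2(0,T;H^1(\Omega))$. (The Neumann problem on a box reduces to the Dirichlet problem on a larger box by even reflection and multiplication by a cut-off function.) This justifies the chain rule
\begin{equation}\label{chain}
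\Big[\intO G(u)\varphi\Big]_0^t=\iint_{Q_t}\Big(G(u)\pa_t\varphi+\varphi\sum_i\pa_iG(u)f_i(u)-\sum_id_i\nabla u_i\cdot\nabla\big(\varphi\,\pa_iG(u)\big)\Big)
\end{equation}
for $\varphi\in C^1(\overline{Q_T})$ and for every smooth function $G$ on $\R_+^m$ which is affine outside a compact set. It also allows us to test the $i$-th equation with $\min\{u_i,k\}/k$. By dominated convergence,
\begin{equation}\label{trunc}
\frac{d_i}k\iint_{\{u_i\le k\}}|\nabla u_i|^2\le\intO\frac{u_{i,0}^2}{2k}+\iint_{Q_T}|f_i(u)|\frac{\min\{u_i,k\}}k\longrightarrow0\quad\text{as }k\to\infty .
\end{equation}

We write
\[
\Sigma=\sum_iu_i,\qquad h(u)=\sum_iu_i(\log u_i+\mu_i-1),\qquad \mathcal D(u)=-\sum_if_i(u)(\log u_i+\mu_i),
\]
with the conventions that $\mathcal D(u)=0$ if some $u_i$ vanishes, and $|\nabla u_i|^2/u_i=0$ on $\{u_i=0\}$. Fix a smooth function $\zeta_0:\R\to[0,1]$ which equals one on $(-\infty,1]$, vanishes on $[2,\infty)$ and satisfies $(\zeta_0')^2\le C\zeta_0$. For a large integer $\Lambda$ let $\zeta(\Sigma)=\zeta_0(\Lambda^{-1}\log\Sigma)$. Then
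\begin{equation}\label{zeta}
|\zeta'|\le\frac{C\sqrt\zeta}{\Lambda\Sigma},\qquad|\zeta''|\le\frac C{\Lambda\Sigma^2},
\end{equation}
where $C$ does not depend on $\Lambda$.

\begin{lemma}\label{lem-entropy}
Assume \eqref{A1}, \eqref{A2} and \eqref{E}. Then for all $t\in(0,T]$,
\begin{equation}\label{entropy}
\intO h(u(t))+\iint_{Q_t}\Big(\sum_id_i\frac{|\nabla u_i|^2}{u_i}+\mathcal D(u)\Big)\le\intO h(u_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $h_0(u)=\sum_iu_i(\log(u_i/\Sigma)+\mu_i)$. Then $|h_0|\le C\Sigma$, and
\[
\pa_ih_0=\log(u_i/\Sigma)+\mu_i,\qquad |\pa_ih_0|\le C(\Sigma/u_i)^{1/2}.
\]
Define $\beta$ by $\beta''=\zeta/\Sigma$ and $\beta=\Sigma\log\Sigma-\Sigma$ for $\Sigma\le e^\Lambda$, and put
\[
h_\Lambda(u)=\zeta(\Sigma)h_0(u)+\beta(\Sigma).
\]
This function equals $h$ for $\Sigma\le e^\Lambda$ and is affine for $\Sigma\ge e^{2\Lambda}$. It is bounded below uniformly in large $\Lambda$, since $\beta\ge(\Lambda-1)\Sigma$ for $\Sigma\ge e^\Lambda$. Its Hessian is
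\[
\pa_i\pa_jh_\Lambda=\zeta\,\frac{\delta_{ij}}{u_i}+\zeta'(\pa_ih_0+\pa_jh_0)+\zeta''h_0 .
\]
By \eqref{zeta} and Young's inequality, for all $p_1,\ldots,p_m\in\R^n$,
\begin{equation}\label{Hess}
\sum_{i,j}d_i\,\pa_i\pa_jh_\Lambda\,p_i\cdot p_j\ge\Big(1-\frac1\Lambda\Big)\zeta\sum_id_i\frac{|p_i|^2}{u_i}-\frac{C|p|^2}{\Lambda\Sigma}\mathbf 1_{\{e^\Lambda\le\Sigma\le e^{2\Lambda}\}} .
\end{equation}

Apply \eqref{chain} with $\varphi=1$ and $G(u)=h_\Lambda(u^\eps)$, where $u_i^\eps=u_i+\eps$. Below, $\zeta$ is evaluated at $\sum_iu_i^\eps$. By \eqref{A2}, the terms of $\pa_ih_\Lambda$ which do not depend on $i$ drop out of the reaction term. By the local Lipschitz continuity of $f$, this term equals
\[
\zeta\sum_if_i(u)(\log u_i^\eps+\mu_i)\le-\zeta\,\mathcal D(u^\eps)+C_\Lambda\eps|\log\eps| .
\]
The last term of \eqref{Hess} contributes at most
\[
\frac C\Lambda\sum_{k=\Lambda}^{2\Lambda-1}e^{-k}\sum_i\iint_{\{u_i\le e^{k+1}\}}|\nabla u_i|^2,
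\]
which tends to zero as $\Lambda\to\infty$ by \eqref{trunc}. We let $\eps\to0$ and then $\Lambda\to\infty$. Since $\mathcal D\ge0$ by \eqref{E}, Fatou's lemma gives \eqref{entropy}.
\end{proof}

\subsection{Relative entropy - Proof of Theorem \ref{th3}}
The remaining argument is that of Fischer \cite{Fischer17}. We include it because it is short in our setting.

\begin{proof}[\textbf{Proof of Theorem \ref{th3}}]
Let $w_i=\log v_i+\mu_i$, so that $\pa_tw_i=d_i(\Delta w_i+|\nabla w_i|^2)+f_i(v)/v_i$. For a fixed large $\Lambda$, put
\[
\mathcal H=h(u)-\zeta(\Sigma)\sum_iu_iw_i+\sum_iv_i .
\]
Where $\Sigma\le e^\Lambda$ we have $\mathcal H=\sum_i(u_i\log(u_i/v_i)-u_i+v_i)\ge c|u-v|^2$, and elsewhere $\mathcal H\ge1$. At $t=0$ we have $\mathcal H=0$, and $\intO\sum_iv_i$ is constant by \eqref{A2}.

Subtract from \eqref{entropy} the identities \eqref{chain} with $G=\zeta(\Sigma)u_j$ and $\varphi=w_j$, for $j=1,\ldots,m$. Insert the equation for $w_j$ and integrate the term containing $\Delta w_j$ by parts. This gives $\intO\mathcal H(t)\le\iint_{Q_t}\mathcal I$, and we estimate the integrand $\mathcal I$ on two sets.

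On $\{\Sigma\le e^\Lambda\}$ it equals
\[
-\sum_id_i\Big(\frac{|\nabla u_i|^2}{u_i}-2\nabla u_i\cdot\nabla w_i+u_i|\nabla w_i|^2\Big)-\mathcal D(u)-\sum_if_i(u)w_i-\sum_if_i(v)\frac{u_i}{v_i}.
\]
The gradient part is non-positive. The remaining part is bounded above. For $u$ near $v$ it equals, by \eqref{A2},
\[
\sum_i\Big(f_i(u)\log\frac{u_i}{v_i}-f_i(v)\Big(\frac{u_i}{v_i}-1\Big)\Big)=O(|u-v|^2).
\]
Hence $\mathcal I\le C\mathcal H$ on this set.

On $\{\Sigma>e^\Lambda\}$, the terms from \eqref{chain} which are quadratic in $\nabla u$ are bounded by $C|\nabla u|^2/(\Lambda\Sigma)$, by \eqref{zeta}, with $C$ independent of $\Lambda$. The other terms from \eqref{chain} vanish for $\Sigma\ge e^{2\Lambda}$ and are bounded by $C_\Lambda(1+|\nabla u|)$. For large $\Lambda$, the sum $\sum_id_i|\nabla u_i|^2/u_i$ absorbs all gradient terms. So $\mathcal I\le C_\Lambda\le C_\Lambda\mathcal H$ on this set as well.

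Gronwall's lemma now yields $\mathcal H=0$, that is, $u=v$.
\end{proof}

\end{document}
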